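\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Monge-Amp\`ere equation in convex cones]{Classification of solutions of the Monge-Amp\`ere equation in convex cones and asymptotics at corners}
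\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension, all convex solutions of $\det D^2u=c$ in an arbitrary convex cone other than a half-space, with Dirichlet data homogeneous of degree two. No growth, sign or sub-solution condition is imposed on the solution. Solutions exist exactly when $c$ is at most a critical constant $c^*$, and any two of them are ordered. For $c<c^*$ there are exactly four up to rescaling, and two of these are homogeneous. As a consequence, at any corner of any convex domain, a solution of the Dirichlet problem either has a conical singularity or is asymptotic to one of these homogeneous solutions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain and let $f>0$. We study convex solutions of
\begin{equation}\label{dp}
\det D^2u=f\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega.
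\end{equation}
Their behavior at smooth boundary points is well understood. Global $C^{2,\alpha}$ estimates go back to Ivochkina \cite{Iv}, Krylov \cite{Kr} and Caffarelli-Nirenberg-Spruck \cite{CNS}, and their sharp forms are due to Trudinger-Wang \cite{TW} and Savin \cite{Sa}. At a corner of $\Omega$, rescaling leads to the problem
\begin{equation}\label{cone}
\det D^2u=c\quad\text{in }V,\qquad u=q\quad\text{on }\partial V,
\end{equation}
where $V$ is the tangent cone, $c>0$ is a constant and $q$ is homogeneous of degree two. The basic question is thus to find all solutions of \eqref{cone}. Le-Savin answered it in the plane.

\begin{theoremA}[\cite{LS}]
Let $V=(\R_+)^2$ and $q=|x|^2/2$. For $c>1$, \eqref{cone} has no nonnegative solution, and for $c=1$ its only nonnegative solution is $q$. For $c<1$, every solution is one of the polynomials $q\pm\sqrt{1-c}\,x_1x_2$ or a quadratic rescaling of one of two further solutions. The first of these lies between the polynomials, and the second has a conical singularity at the origin.
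\end{theoremA}

From this they derived global $C^{2,\alpha}$ estimates in polygons when a strict $C^2$ sub-solution exists. Higher order expansions were obtained in \cite{HS1}. The proof of Theorem A uses conformal maps and a maximum principle for $u_{12}$, both special to the plane.

In higher dimensions, Huang-Shen \cite{HS} proved Liouville theorems for solutions of \eqref{cone} that lie above a suitable quadratic polynomial, in cones where a quadratic solution exists. They deduced global $C^2$ and $C^{2,\alpha}$ regularity in polytopes, assuming a $C^2$ sub-solution, an angle condition, and the compatibility condition $\det D^2\varphi=f$ on the faces of codimension at least three. The last condition fails for generic data, as Le-Savin had observed for the cube. In that case \eqref{cone} has no quadratic solution. To our knowledge it was not known whether blow-ups are then homogeneous, whether they are unique, or how many of them there can be.

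In this paper we classify the solutions of \eqref{cone} for all convex cones with a corner, in all dimensions. We use the following notation.
\begin{itemize}
\item $V$ is an open convex cone with vertex $0$ which is neither $\R^n$ nor a half-space. It may contain lines, and no regularity of $\partial V$ is assumed. We put $V_R=V\cap B_R$.
\item A \emph{corner} of $\Omega$ is a boundary point whose tangent cone is not a half-space.
\item A \emph{solution} is a convex Alexandrov solution, continuous up to the boundary. A \emph{sub-solution} is defined in the same way, with ``$\ge$'' in the equation and with the same boundary values.
\item $u_\lambda(x)=\lambda^{-2}u(\lambda x)$. We call $u$ \emph{homogeneous} if $u_\lambda=u$ for all $\lambda>0$. Two functions are \emph{ordered} if one is everywhere at most the other.
\end{itemize}

\begin{definition}
A homogeneous function $q\in C(\partial V)$ is \emph{admissible} if it is positive on $\partial V\setminus\{0\}$ and convex on every segment contained in $\partial V$.
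\end{definition}

\begin{definition}
Let $0$ be a corner, and let $u$ be convex with boundary values $O(|x|^2)$. We say that $u$ has a \emph{conical singularity} at $0$ if $u(y)<0$ for some $y$.
\end{definition}

A conical singularity forces $u(ty)\le-t|u(y)|$ for $0<t<1$. It occurs exactly when $u$ is not differentiable at $0$; see Section \ref{s6}.

\begin{theorem}\label{main1}
Let $q$ be admissible. There is a constant $c^*=c^*(V,q)\in(0,\infty)$ such that \eqref{cone} has a solution if and only if $c\le c^*$. For each such $c$, any two solutions are ordered. Moreover:
\begin{itemize}
\item[(i)] If $c<c^*$, there are exactly two homogeneous solutions $P^-\le P^+$. There are two non-homogeneous solutions $\un P$ and $\ov P$, with $\un P\le P^-\le\ov P\le P^+$, such that the solutions of \eqref{cone} are precisely
\[
P^+,\qquad P^-,\qquad \ov P_\lambda,\qquad \un P_\lambda\qquad(0<\lambda<\infty).
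\]
As $\lambda\to\infty$, both $\ov P_\lambda$ and $\un P_\lambda$ tend to $P^-$. As $\lambda\to0$, $\ov P_\lambda$ tends to $P^+$. The solution $\un P$ has a conical singularity at $0$.
\item[(ii)] If $c=c^*$, there is exactly one homogeneous solution, denoted by $P^+=P^-$. All other solutions are rescalings of a single solution $\un P\le P^-$ with a conical singularity at $0$.
\end{itemize}
\end{theorem}

In general $P^\pm$ are not polynomials, and we do not claim that they are strictly convex or smooth up to $\partial V$. Here are some cases where the theorem becomes explicit.

\begin{cor}\label{explicit}
\begin{itemize}
\item[(a)] Let $V=V'\times\R^k$ and $q=q'(x')+|x''|^2/2$ with $q'$ admissible. Then every solution has the form $u'(x')+|x''|^2/2$. In particular, Theorem A extends to $(\R_+)^2\times\R^{n-2}$.
\item[(b)] Let $q=|x|^2/2$ and $c=1$, and let $\lambda_1$ be the first Dirichlet eigenvalue of $V\cap\mathbb S^{n-1}$. Then $q$ is the only solution with $u\ge q$ if and only if $\lambda_1\ge2n$. It is the only nonnegative solution if and only if $\lambda_1=2n$.
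\item[(c)] Let $V=\{x_n>|x'|\}$ and let $q$ be a positive definite quadratic form. Then every homogeneous solution is a quadratic polynomial. For $q=|x|^2/2$ one has $c^*=2^n(n-1)^{n-1}/n^n$.
\end{itemize}
\end{cor}

The sufficiency of $\lambda_1>2n$ in the first assertion of (b) is \cite[Theorem 3.1]{HS}.

We return to \eqref{dp}. Let $0$ be a corner of $\Omega$ with tangent cone $V$. We assume that, after subtraction of an affine function,
\begin{equation}\label{data}
0<f\in C(\ov\Omega),\qquad \varphi(x)=q(x)+o(|x|^2)\quad\text{on }\partial\Omega,
\end{equation}
where $q$ is a quadratic form whose restriction to $\partial V$ is admissible. For a polytope, this holds on all faces of codimension at least two if $\varphi\in C^2(\ov\Omega)$ and $D^2\varphi$ is positive definite along each facet. Below, $P^\pm$ are the homogeneous solutions for $c=f(0)$.

\begin{theorem}\label{main2}
Let $u$ solve \eqref{dp} and assume \eqref{data}. Then either $u$ has a conical singularity at $0$, or $f(0)\le c^*(V,q)$ and
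\[
u(x)=P(x)+o(|x|^2)\quad\text{as }x\to0,\qquad\text{with }P=P^+\text{ or }P=P^-.
\]
\end{theorem}

No sub-solution is assumed, and no rate is required for the convergence of the data or of the rescaled domains. The next theorem shows that a sub-solution selects $P^+$.

\begin{theorem}\label{main3}
In Theorem \ref{main2}, suppose also that $f\in C^\beta(\ov\Omega)$ for some $\beta\in(0,1)$.
\begin{itemize}
\item[(i)] If \eqref{dp} has a sub-solution $\un u\not\equiv u$ which is differentiable at $0$, then $u=P^++o(|x|^2)$.
\item[(ii)] Suppose that $\Omega$ coincides with $V$ near $0$, that $\varphi=q+O(|x|^{2+\beta})$, and that $f(0)<c^*$. If $u=P^++o(|x|^2)$, then
\[
u(x)=P^+(x)+O(|x|^{2+\alpha})
\]
for some $\alpha>0$ depending only on $V,q,f(0)$ and $\beta$.
\end{itemize}
\end{theorem}

\begin{remark}
If $\un u\in C^2(\ov\Omega)$ is a strict sub-solution, then $f(0)<\det D^2\un u(0)\le c^*$. For $f\in C^\beta$ and $\varphi\in C^{2,\beta}$, Theorem \ref{main3} then gives an expansion of order $2+\alpha$ at each corner of every convex polytope, simple or not, with no compatibility or angle condition. Part (i) also shows that the profile $P^-\ne P^+$ is exceptional: among the right-hand sides $tf$, $t>0$, it occurs for at most one $t$.
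\end{remark}

The proof of Theorem \ref{main1} has three ingredients. The first is a monotonicity formula involving $u$ and its Legendre transform, which shows that blow-downs are homogeneous. The second is a spectral gap: at any homogeneous solution, a sign-changing solution of the linearized Dirichlet problem grows faster than quadratically. This follows from the Brascamp-Lieb inequality with the weight $x_1x_2$, and implies that two solutions with the same blow-down are ordered. Since Pogorelov type singularities are not excluded, we must also show that linearized solutions vanish on the singular set. The third ingredient is a connectedness argument, which compares solutions with different blow-downs.

Several of these ideas have precedents. Different monotonicity formulas were found by Collins-Tong \cite{CT} for optimal transport and by Jin-Mooney-Sen-Tu-Xiong \cite{JMSTX} for an obstacle problem. The Brascamp-Lieb inequality for homogeneous potentials is studied in \cite{KLR}, and Collins-Firester-Tong \cite{CFT} use it to split homogeneous optimal transport maps. Counting solutions through a bound on the second eigenvalue is familiar from the Gelfand problem \cite{Su}. Sliding with a maximum principle in sets of small measure is taken from \cite{BN}. Conical solutions were constructed by exhaustion in \cite{LS,HS}.

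Section \ref{s2} contains a compactness lemma and a growth lemma. The monotonicity formula is proved in Section \ref{s3}, and the linearized equation is studied in Section \ref{s4}. We prove Theorem \ref{main1} and Corollary \ref{explicit} in Section \ref{s5}, and Theorems \ref{main2} and \ref{main3} in Section \ref{s6}.

\section{Compactness and a growth lemma}\label{s2}

We use freely the comparison principle and the stability of Alexandrov solutions under locally uniform limits \cite{Fi}. We also need the following known facts, in which $D$ is a convex domain.

\smallskip
\noindent\textbf{(F1)} Let $D$ be bounded. The Dirichlet problem with a bounded nonnegative right-hand side is uniquely solvable if the boundary datum extends to a convex function in $C(\ov D)$ \cite{Ha}. If $\psi$ is convex and vanishes on $\partial D$, Alexandrov's estimate reads
\[
|\psi(x)|^n\le C_n(\diam D)^{n-1}\dist(x,\partial D)\int_D\det D^2\psi .
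\]
If $\det D^2u\ge c$ in $D$, then John's lemma and the interior gradient bound give
\begin{equation}\label{vol}
c|D|^2\le C_n(\osc_Du)^n.
\end{equation}
If $\det D^2v_i\ge f_i$ for $i=1,2$, then $\det D^2(v_1+v_2)\ge(f_1^{1/n}+f_2^{1/n})^n$. In particular, convex combinations of sub-solutions are sub-solutions.

\smallskip
\noindent\textbf{(F2)} Let $\det D^2u=f$ in $D$ with $0<f\in C^\beta$. Let $\cR(u)$ be the set of $x\in D$ such that some supporting affine function touches $u$ only at $x$. By Caffarelli \cite{C1,C2}, $\cR(u)$ is open and $u$ is locally $C^{2,\beta}$ there, and smooth if $f$ is constant. A contact set containing more than one point has no extreme point in $D$. By Mooney \cite[Theorem 1.1]{Mo}, $\mathcal H^{n-1}(D\setminus\cR(u))=0$. Hence $\cR(u)$ is connected and has full measure.

Suppose that $u^k\to u$ locally uniformly, with right-hand sides bounded in $C^\beta$ and bounded away from zero. Small sections of $u$ at points of $\cR(u)$ are compactly contained in $D$, and so are the nearby sections of $u^k$. Thus each compact subset of $\cR(u)$ lies in $\cR(u^k)$ for large $k$, and the convergence is in $C^2$ there.

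\smallskip
\noindent\textbf{(F3)} Let $u$ be as in (F2), and let $v$ be convex with $\det D^2v\ge f$. Write $(u^{ij})=(D^2u)^{-1}$. The arithmetic-geometric mean inequality gives $u^{ij}(u-v)_{ij}\le0$ in $\cR(u)$, in the viscosity sense and in the sense of measures. So if $v\le u$, then either $v\equiv u$ or $v<u$ in all of $\cR(u)$.

\smallskip
There are two independent linear functions which are positive on $V$. After a volume preserving linear change of variables, we assume
\[
V\subset\{x_1>0,\ x_2>0\}.
\]
Lines parallel to $e_1-e_2$ then show that, for every convex domain $\Omega\subset V$,
\begin{equation}\label{chord}
\text{each $x\in\Omega$ lies on a segment with end points in }\partial\Omega\cap B_{3|x|}.
\end{equation}

Fix an admissible $q$. Let $\cS_c$ be the set of solutions of \eqref{cone}, with the topology of locally uniform convergence on $\ov V$, and let $\cP_c\subset\cS_c$ be the set of homogeneous solutions. Fix a ball $B\Subset V_1$ with center $z$, and put
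\[
I(u)=\int_Bu\,dx.
\]
Positive constants $\delta$ and $C$ may change from line to line.

\begin{lemma}\label{bounds}
\begin{itemize}
\item[(i)] There is a homogeneous convex function $\bar q\in C(\ov V)$, positive away from $0$, such that $\bar q=q$ on $\partial V$ and $u\le\bar q$ for all $u\in\cS_c$.
\item[(ii)] Let $u$ be convex in $V$, with $u\le C_0|x|^2$ and $\det D^2u\ge c$. If $\ell\le u$ is affine, then
\begin{equation}\label{lower}
u(x)-\ell(x)\ge\delta c|x|^2-|\ell(0)|-|\nabla\ell|^2,\qquad\delta=\delta(V,C_0).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $K$ be the convex hull of the compact set $\{x\in\partial V:q(x)\le1\}$, and let $\bar q$ be the square of the Minkowski functional of $K$. It is convex, lower semicontinuous and positive away from $0$, and it is finite on $\ov V$ by \eqref{chord}. Each $x\in\ov V$ is a convex combination of boundary points at which $q\le\bar q(x)$. This gives $u\le\bar q$. If $x\in\partial V$, these points lie in one supporting hyperplane of $V$, and $q$ is convex on its intersection with $\ov V$. Hence $\bar q=q$ on $\partial V$.

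Let $x^k\in V$ tend to $x\in\partial V$. The ray from $z$ through $x^k$ leaves $V$ at a point $y^k$, and $y^k\to x$. Convexity on $[z,y^k]$ gives $\limsup\bar q(x^k)\le q(x)$. So $\bar q$ is continuous.

(ii) Take any $r>0$ with $r^2>u(x)-\ell(x)+|\ell(0)|+|\nabla\ell|^2$. The convex hull of $\{x\}\cup V_r$ has volume at least $\delta r^{n-1}|x|$, and on it $0\le u-\ell\le(C_0+2)r^2$. By \eqref{vol}, $c|x|^2\le Cr^2$.
\end{proof}

In the next lemma $q$ is extended in any way to a continuous homogeneous function on $\ov V$.

\begin{lemma}\label{compact}
Let $\Omega_k\subset V$ be convex domains which eventually contain each compact subset of $V$. Let $u^k\in C(\ov\Omega_k)$ be convex with $\det D^2u^k=f_k$. Suppose that $I(u^k)$ is bounded below and that, for some $c>0$ and every $R$,
\[
\sup_{\Omega_k\cap B_R}|f_k-c|+\sup_{\partial\Omega_k\cap B_R}|u^k-q|\to0.
\]
Then there is $u\in\cS_c$ such that, along a subsequence, $\sup_{\Omega_k\cap B_R}|u^k-u|\to0$ for every $R$.
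\end{lemma}

\begin{proof}
By \eqref{chord}, $u^k\le C_0|x|^2+o(1)$ on bounded sets. Since $I(u^k)$ is bounded below, a subsequence converges locally uniformly in $V$ to a convex $u\le C_0|x|^2$ with $\det D^2u=c$. It remains to show that $u^k(x^k)\to q(x)$ whenever $\Omega_k\ni x^k\to x\in\partial V$.

The ray from $z$ through $x^k$ leaves $\Omega_k$ at a point tending to $x$. As above, this gives $\limsup u^k(x^k)\le q(x)$.

For the other inequality, take an affine $\ell\le\bar q-\ep$ with $\ell(x)\ge q(x)-2\ep$. The convex sets $D_k=\{u^k<\ell\}$ lie in a fixed ball for large $k$. Indeed, otherwise $u-\ell$ would be bounded above on a ray in $V$ starting at $z$, contrary to \eqref{lower}. In that ball $u^k>\ell$ on $\partial\Omega_k$ for large $k$, so $u^k=\ell$ on $\partial D_k$. Alexandrov's estimate yields
\[
\ell(x^k)-u^k(x^k)\le C\dist(x^k,\partial V)^{1/n}\to0.
\]
Now let $\ep\to0$.
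\end{proof}

Thus each set $\{u\in\cS_c:I(u)\ge a\}$ is compact. Applying \eqref{lower} to supporting functions at $z$, we get on this set the uniform bounds
\begin{equation}\label{two}
\delta\bar q-C\le u\le\bar q.
\end{equation}
By scaling, every $P\in\cP_c$ satisfies $P\ge\delta\bar q$. Hence $I>0$ on $\cP_c$, and $\cP_c$ is compact.

The next lemma controls the difference of two solutions without any strict convexity.

\begin{lemma}\label{barrier}
Let $D$ be a bounded convex domain, and let $u,v\in C(\ov D)$ be convex with $u\ge0$ and $\det D^2v\ge\det D^2u=c$. If $M\ge0$ and $v-u\le Mu$ on $\partial D$, then for $x\in D$,
\[
(v-u)(x)\le M\Big(u(x)+C_n\big[c\,(\diam D)^{n-1}\dist(x,\partial D)\,|\{v>u\}|\big]^{1/n}\Big).
\]
\end{lemma}

\begin{proof}
Let $E=\{x\in D:v>u\}$, and solve $\det D^2\psi=c\chi_E$ in $D$ with $\psi=0$ on $\partial D$. In $E$ we have $\det D^2(v+M\psi)\ge(1+M)^nc$, and on $\partial E$ we have $v+M\psi\le(1+M)u$. By comparison, $v-u\le M(u-\psi)$ in $E$. This is trivial outside $E$. Apply Alexandrov's estimate to $\psi$.
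\end{proof}

We write $w_\pm=\max(\pm w,0)$.

\begin{lemma}\label{growth}
There are $R_0\ge2$ and $C$, depending only on $V,q,c$, with the following property. Let $u\in\cS_c$ with $I(u)\ge0$, let $v$ be a sub-solution of \eqref{cone}, and put $w=v-u$. Then
\begin{equation}\label{gr1}
w(x)\le C\big[\dist(x,\partial V)\,|\{w>0\}\cap V_{R_0}|\big]^{1/n}\sup_{V_{R_0}}w_+,\qquad x\in V_1.
\end{equation}
In particular,
\begin{equation}\label{gr2}
0<\sup_{V_{R_0}}w_+\le A\sup_{V_1}w_+\quad\Longrightarrow\quad|\{w>0\}\cap V_{R_0}|\ge(CA)^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell$ support $u$ at $x\in V\cap\ov B_1$. For a unit vector $e\in\ov V$, \eqref{two} gives $\nabla\ell\cdot e\le u(x+e)-u(x)\le C$. Also $\ell(0)\le0$. So $\ell(y)\le C|y|$ in $\ov V$, and by \eqref{two} we can fix $R_0$ such that
\begin{equation}\label{sep}
u-\ell\ge1\quad\text{on }\ov V\cap\partial B_{R_0}.
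\end{equation}
Apply Lemma \ref{barrier} to $u-\ell$ and $v-\ell$ in $V_{R_0}$, with $M=\sup_{V_{R_0}}w_+$.
\end{proof}

\section{A monotonicity formula}\label{s3}

For $u\in\cS_c$ let $u^*(p)=\sup_{x\in\ov V}(p\cdot x-u(x))$, and define $\bar q^*$ in the same way. By \eqref{two}, $\bar q^*\le u^*<\infty$ on $\R^n$. Set
\[
W(u)=\int_Ve^{-u}\,dx+\frac1c\int_{\R^n}\big(e^{-u^*}-e^{-\bar q^*}\big)\,dp.
\]

\begin{theorem}\label{mono}
The functional $W$ is finite and continuous on $\cS_c$. For $u\in\cS_c$ and $0<a<b$,
\begin{equation}\label{monof}
W(u_a)-W(u_b)=\int_a^b\frac{d\lambda}\lambda\int_V\xi_\lambda\big(1-e^{-\xi_\lambda}\big)e^{-u_\lambda}\,dx\ge0,
\end{equation}
where $\xi=x\cdot\nabla u-2u$. The family $\{u_\lambda\}_{\lambda\ge1}$ is precompact, and its limit points as $\lambda\to\infty$ are homogeneous.
\end{theorem}

\begin{proof}
For almost every $p$, the supremum defining $u^*(p)$ is attained only at $x=\nabla u^*(p)$, and
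\begin{equation}\label{dual}
p\cdot\nabla u^*(p)-2u^*(p)=2u(x)-p\cdot x.
\end{equation}
If $x\in\partial V$, then $u(x)=\bar q(x)$, so $u^*(p)=\bar q^*(p)$. Moreover $t\mapsto tp\cdot x-t^2u(x)$ is then maximal at $t=1$, so \eqref{dual} vanishes. The remaining $p$ form, up to a null set, the image of $\cR(u)$ under the diffeomorphism $\nabla u$. There $dp=c\,dx$, $u^*(p)=u(x)+\xi(x)$, and \eqref{dual} equals $-\xi(x)$. In particular,
\[
W(u)=\int_V\big(e^{-u}+e^{-u-\xi}-e^{-\bar q^*(\nabla u)}\big)\,dx.
\]
By convexity, $u(x)\le x\cdot\nabla u(x)\le u(2x)-u(x)$. With the constant $\delta$ of \eqref{two}, we obtain $|\xi|\le C(1+|x|^2)$ and
\begin{equation}\label{dom}
u+\xi\ge\bar q^*(\nabla u)\ge\frac\delta2\,x\cdot\nabla u-\bar q\Big(\frac\delta2x\Big)\ge\frac{\delta^2}4\bar q-C.
\end{equation}
These bounds are uniform on compact subsets of $\cS_c$. The gradients of a convergent sequence of convex functions converge almost everywhere. So $W$ is finite and continuous, by dominated convergence.

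We have $(u_\lambda)^*=(u^*)_\lambda$. For fixed $x$ and $p$, the functions $u_\lambda(x)$ and $u^*_\lambda(p)$ are locally Lipschitz in $\lambda$, and almost everywhere
\[
\lambda\partial_\lambda u_\lambda=\xi_\lambda,\qquad\lambda\partial_\lambda u^*_\lambda=p\cdot\nabla u_\lambda^*-2u_\lambda^*.
\]
The change of variables above, applied to $u_\lambda$, gives
\[
\int_V\lambda\partial_\lambda e^{-u_\lambda}\,dx=-\int_V\xi_\lambda e^{-u_\lambda}\,dx,\qquad
\frac1c\int_{\R^n}\lambda\partial_\lambda e^{-u^*_\lambda}\,dp=\int_V\xi_\lambda e^{-u_\lambda-\xi_\lambda}\,dx.
\]
By \eqref{dom} these integrals converge absolutely, uniformly for $\lambda\in[a,b]$. Fubini's theorem proves \eqref{monof}.

By \eqref{two}, $I(u_\lambda)$ is bounded below for $\lambda\ge1$, which gives precompactness. The monotone function $W(u_\lambda)$ therefore has a finite limit at infinity. If $v$ is a limit point of $u_\lambda$, then $W(v_\lambda)$ is constant. By \eqref{monof}, $x\cdot\nabla v=2v$ almost everywhere.
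\end{proof}

\section{The linearized equation in the cones}\label{s4}

In this section we fix $P\in\cP_c$ and write $\cR=\cR(P)$. This is a connected open cone. Since $\det D^2P$ is constant,
\[
L=P^{ij}\partial_{ij}=\partial_i(P^{ij}\partial_j)
\]
is the Laplace-Beltrami operator of the metric $g=D^2P$ on $\cR$, whose volume form is $\sqrt c\,dx$. Put $\rho=\sqrt{2P}$ and $\Sigma=\cR\cap\{\rho=1\}$. The identity $D^2P(x)x=\nabla P(x)$ shows that $g=d\rho^2+\rho^2g_\Sigma$, so
\[
L=\partial_\rho^2+\frac{n-1}\rho\partial_\rho+\frac1{\rho^2}\Delta_\Sigma.
\]
The manifold $\Sigma$ is connected and has finite volume. For $E\subset\Sigma$, let $C_E$ be the cone over $E$. Let $H_0^1(\Sigma)$ be the completion of $C_c^\infty(\Sigma)$ in the $H^1$ norm.

Set
\[
dm=e^{-P}dx,\qquad\omega=\sqrt{x_1x_2},\qquad\kappa=-L\omega/\omega.
\]
The matrix $D^2\omega$ is negative semidefinite and nowhere zero, so $\kappa>0$ in $\cR$.

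\begin{lemma}\label{BL}
For all $F\in C_c^\infty(\cR)$,
\begin{equation}\label{gap}
\int|\nabla F|_g^2\,dm\ge\int(2+\kappa)F^2\,dm-\frac{\big(\int F\omega\,dm\big)^2}{\int\omega^2\,dm}.
\end{equation}
\end{lemma}

\begin{proof}
Since $P^{ij}P_i=x_j$, we have
\[
e^P\partial_i(e^{-P}P^{ij}\omega_j)=L\omega-x\cdot\nabla\omega=-(1+\kappa)\omega.
\]
Multiply by $F^2/\omega$ and integrate against $dm$. With $G=F/\omega$, this gives
\begin{equation}\label{gs}
\int|\nabla F|_g^2\,dm=\int|\nabla G|_g^2\,\omega^2dm+\int(1+\kappa)F^2\,dm.
\end{equation}
The Brascamp-Lieb inequality \cite[Theorem 4.1]{BL} (see \cite[Theorem 7.1]{CFT} for the version on convex domains) states that
\[
\int_D\Phi^{ij}G_iG_j\,e^{-\Phi}\ge\int_DG^2e^{-\Phi}-\frac{\big(\int_DGe^{-\Phi}\big)^2}{\int_De^{-\Phi}}
\]
if $D$ is bounded and convex, $\Phi$ and $G$ are smooth on $\ov D$, and $D^2\Phi>0$. Take $\operatorname{supp}F\subset D\Subset V$ and
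\[
\Phi=P*\eta_\ep+\ep|x|^2-\log(x_1x_2),
\]
where $\eta_\ep$ is a mollifier. Then $D^2\Phi\ge D^2(P*\eta_\ep)$, and the latter tends to $D^2P$ uniformly on $\operatorname{supp}F$. Let $\ep\to0$, and then let $D$ increase to $V$. We obtain
\[
\int|\nabla G|_g^2\,\omega^2dm\ge\int F^2\,dm-\frac{\big(\int F\omega\,dm\big)^2}{\int\omega^2\,dm}.
\]
Together with \eqref{gs} this proves \eqref{gap}.
\end{proof}

\begin{prop}\label{spec}
The operator $-\Delta_\Sigma$ with form domain $H_0^1(\Sigma)$ has discrete spectrum. Its eigenvalues are $\mu_j(\mu_j+n-2)$, where $1\le\mu_1<\mu_2\le\cdots$, and
\[
\mu_2>2.
\]
\end{prop}

\begin{proof}
\emph{Step 1. Discreteness.} Let $E\Subset\Sigma$ be a smooth domain, with first Dirichlet eigenfunction $\phi>0$ and eigenvalue $\mu(\mu+n-2)$, $\mu>0$. Then $h=\rho^\mu\phi$ solves $Lh=0$ in $C_E$. Normalize $h$ so that its maximum on $C_E\cap\ov B_1$ is $1$, and let $\ell$ support $P$ at a maximum point. By \eqref{sep}, the function $h-R_0^\mu(P-\ell)$ is nonpositive on $\partial(C_E\cap B_{R_0})$. It takes the value $1$, and $L$ applied to it equals $-nR_0^\mu$. Since $\det(P^{ij})=1/c$, the Alexandrov-Bakelman-Pucci estimate \cite[Theorem 9.1]{GT} gives
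\[
1\le CR_0^\mu|C_E\cap B_{R_0}|^{1/n},
\]
with $C$ independent of $E$. So $\mu\to\infty$ as the volume of $E$ tends to zero.

For each $A$ there is therefore a compact $K\subset\Sigma$ such that $\int|\nabla\phi|^2\ge A\int\phi^2$ on $C_c^\infty(\Sigma\setminus K)$. Let $\chi\in C_c^\infty(\Sigma)$, $0\le\chi\le1$, equal $1$ near $K$. Suppose $\phi^k\rightharpoonup0$ in the unit ball of $H_0^1(\Sigma)$. Then $\phi^k\to0$ in $L^2_{\rm loc}$, and the inequality for $(1-\chi)\phi^k$ gives $\limsup\int(\phi^k)^2\le1/A$. Thus $H_0^1(\Sigma)$ embeds compactly in $L^2(\Sigma)$.

Let $\phi_j$ be an orthonormal basis of eigenfunctions. Since $\Sigma$ is connected, the first eigenvalue is simple and we may take $\phi_1>0$. The positive function $\omega|_\Sigma$ satisfies $-\Delta_\Sigma\omega\ge(n-1)\omega$, so $\mu_1\ge1$.

\emph{Step 2. The gap.} The functions $F_j=\rho^{\mu_j}\phi_j$ lie in the closure of $C_c^\infty(\cR)$ for the norm $(\int(|\nabla F|_g^2+F^2)\,dm)^{1/2}$, as one sees by cutting off in $\rho$. By Fatou's lemma, \eqref{gap} holds on this closure. In polar coordinates one finds that the $F_j$ are orthogonal in $L^2(dm)$ and that
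\[
\int\langle\nabla F_i,\nabla F_j\rangle_g\,dm=\mu_j\int F_iF_j\,dm.
\]
Choose $F\ne0$ in the span of $F_1,F_2$ with $\int F\omega\,dm=0$. Then
\[
\mu_2\int F^2\,dm\ge\int|\nabla F|_g^2\,dm\ge\int(2+\kappa)F^2\,dm>2\int F^2\,dm.\qedhere
\]
\end{proof}

We write $\mu_1(P)$ when the dependence on $P$ matters. The linearized Dirichlet problem is
\begin{equation}\label{lin}
h\in C(\ov V),\qquad Lh=0\ \text{ in }\cR,\qquad h=0\ \text{ on }\ov V\setminus\cR.
\end{equation}

\begin{lemma}\label{liou}
A solution $h$ of \eqref{lin} with polynomial growth is a finite sum $\sum a_j\rho^{\mu_j}\phi_j$. If $h$ changes sign, then $\sup_{V_R}h_\pm\ge\delta R^{\mu_2}$ for both signs and all large $R$.
\end{lemma}

\begin{proof}
Let $\eta=\eta(\rho)\in C_c^\infty(0,\infty)$. The functions $\eta(\pm h-\ep)_+$ have compact support in $\cR$, and Caccioppoli's inequality bounds their energy independently of $\ep$. So $\eta h\in H_0^1(\cR,g)$. In particular $h(\rho,\cdot)\in H_0^1(\Sigma)$ for almost every $\rho$.

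Testing the equation with $\eta\phi_j$ shows that $h_j(\rho)=\int_\Sigma h(\rho,\cdot)\phi_j$ satisfies
\[
h_j''+\frac{n-1}\rho h_j'=\frac{\mu_j(\mu_j+n-2)}{\rho^2}h_j.
\]
As $h_j$ is bounded near $0$, $h_j=a_j\rho^{\mu_j}$. By the growth assumption only finitely many $a_j$ are nonzero. If $h$ changes sign, its component of highest degree has degree at least $\mu_2$. This component is orthogonal to $\phi_1$, so it takes both signs.
\end{proof}

We next show that differences of solutions converge to solutions of \eqref{lin}. The main point is that the limit vanishes on the interior singular set.

\begin{prop}\label{diff}
Let $u^k,v^k\in\cS_c$ both converge to $P$, and let $\ep_k>0$. Suppose that $w^k=(v^k-u^k)/\ep_k$ is uniformly bounded on each bounded set. Then a subsequence of $w^k$ converges locally uniformly on $\ov V$ to a solution of \eqref{lin}.
\end{prop}

\begin{proof}
By (F2), on compact subsets of $\cR$ the functions $w^k$ solve linear equations whose coefficients tend smoothly to $cP^{ij}$. So a subsequence converges locally uniformly in $\cR$ to a solution of $Lh=0$. It suffices to show that $w^k(x^k)\to0$ whenever $x^k\to x\in\ov V\setminus\cR$. By symmetry we only prove $\limsup w^k(x^k)\le0$. For $x\in\partial V$ this follows from \eqref{gr1} after a fixed rescaling.

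Let $x\in V\setminus\cR$, and let $\ell$ support $P$ at $x$. The set $Z=\{P=\ell\}\subset\ov V$ is compact and convex, and by (F2) it contains a point $y\in\partial V$. Put
\[
M=\lim_{\sigma\to0}\ \limsup_{k\to\infty}\ \sup_{\dist(\cdot,Z)<\sigma}w^k,
\]
and suppose for a contradiction that $M>0$.

\emph{Step 1. Normalization.} Along a subsequence there are $z^k\in V$ with $\dist(z^k,Z)\to0$ and $w^k(z^k)\to M$. Let $\eta_k$ be the supremum of $|u^k-P|+|v^k-P|$ on $\{P\le\ell+1\}$. Choose $t_k\to0$ so slowly that
\[
\eta_k+(P-\ell)(z^k)=o(t_k).
\]
The sets $S_k=V\cap\{P<\ell+t_k\}$ contain $z^k$ and shrink to $Z$. Hence $M_k:=\sup_{S_k}w^k\to M$.

By John's lemma there are affine maps $T_k$ with $B_1\subset D_k:=T_k^{-1}S_k\subset B_n$. Define
\[
U^k=\frac{u^k-\ell+\eta_k}{t_k}\circ T_k,\qquad\widetilde U^k=\frac{v^k-\ell+\eta_k}{t_k}\circ T_k,\qquad\hat w^k=w^k\circ T_k.
\]
Then $0\le U^k\le1+o(1)$ and $\widetilde U^k-U^k\to0$ uniformly in $D_k$. Also $U^k\ge1$ on $\partial D_k\setminus T_k^{-1}\partial V$, while $\hat w^k=0$ on $T_k^{-1}\partial V$. The functions $U^k$ and $\widetilde U^k$ have the same constant Hessian determinant $c_k$, which is bounded by \eqref{vol}.

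Fix $s\in[0,M)$. Apply Lemma \ref{barrier} to $U^k$ and $\widetilde U^k-s\ep_k/t_k$, with the constant $(M_k-s)\ep_k/t_k$. For large $k$ we get
\begin{equation}\label{key}
\hat w^k-s\le(M_k-s)\Big(U^k+C_n\big[c_k\dist(\cdot,\partial D_k)\,|D_k\cap\{\hat w^k>s\}|\big]^{1/n}\Big)\quad\text{in }D_k.
\end{equation}

\emph{Step 2. The functions $\hat w^k$ tend to $M$ almost everywhere.} At $T_k^{-1}z^k$ we have $U^k\to0$ and $\hat w^k\to M$. So \eqref{key} implies
\begin{equation}\label{mass}
\liminf_{k\to\infty}c_k|D_k\cap\{\hat w^k>s\}|\ge\delta_n>0\qquad\text{for every }s\in[0,M).
\end{equation}
Pass to a subsequence such that $c_k\to c_\infty>0$, $D_k$ converges to a convex domain $D$, and $U^k,\widetilde U^k\to U$ locally uniformly in $D$. Then $\det D^2U=c_\infty$.

By (F2), on each compact subset of the connected set $\cR(U)$, the nonnegative functions $M_k-\hat w^k$ solve uniformly elliptic linear equations. Choose a compact $K\subset\cR(U)$ with $c_\infty|D\setminus K|<\delta_n$. By \eqref{mass}, $\inf_K(M_k-\hat w^k)\to0$. Harnack's inequality gives $\hat w^k\to M$ everywhere in $\cR(U)$.

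\emph{Step 3. Contradiction.} Let $y^k=T_k^{-1}y\in\partial D_k$, so that $U^k(y^k)\to0$. For $0<\tau<1$, on the ball $(1-\tau)y^k+\tau B_1\subset D_k$ we have $U^k\le\tau+o(1)$ by convexity, and $\dist(\cdot,\partial D_k)\le(n+1)\tau$. If $\tau$ is fixed small enough, \eqref{key} with $s=0$ gives $\hat w^k\le M/2$ on these balls for large $k$. Along a subsequence they converge to a ball in $D$, which meets $\cR(U)$. This contradicts Step 2.
\end{proof}

We end the section with a barrier for later use.

\begin{lemma}\label{sub}
If $\mu>\mu_1$, there are a smooth domain $E\Subset\Sigma$ and a function $b=\rho^\mu\psi$, with $\psi\in C^\infty(\ov E)$, such that $\psi>0$ in $E$, $\psi=0$ and $\nabla\psi\ne0$ on $\partial E$, and $Lb>0$ on $\ov{C_E}\setminus\{0\}$.
\end{lemma}

\begin{proof}
Put $\Lambda=\mu(\mu+n-2)$. Choose $E$ with first eigenvalue $\Lambda'<\Lambda$ and eigenfunction $\phi>0$. For $\psi=\phi+\ep\phi^2$,
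\[
\rho^{2-\mu}Lb=(\Lambda-\Lambda')\phi+\ep\big(2|\nabla\phi|^2+(\Lambda-2\Lambda')\phi^2\big).
\]
By Hopf's lemma this is positive on $\ov E$ for small $\ep>0$.
\end{proof}

\section{Solutions in the cones}\label{s5}

We first combine the spectral gap with the growth lemma. For $u,v\in\cS_c$ put
\[
\Pi_{u,v}(R)=\sup_{V_R}(v-u)_+\cdot\sup_{V_R}(v-u)_-.
\]
This function vanishes identically if and only if $u$ and $v$ are ordered.

\begin{prop}\label{nosign}
There are no sequences $u^k,v^k\in\cS_c$, converging to the same $P\in\cP_c$, such that
\begin{equation}\label{doubling}
0<\Pi_{u^k,v^k}(R)\le R^4\,\Pi_{u^k,v^k}(1)\qquad\text{for all }R\ge1.
\end{equation}
\end{prop}

\begin{proof}
Suppose there are, and write $M_k^\pm(R)=\sup_{V_R}(v^k-u^k)_\pm$. Both functions are nondecreasing, so \eqref{doubling} implies $M_k^\pm(R)\le R^4M_k^\pm(1)$ for $R\ge1$. Exchanging $u^k$ and $v^k$ if necessary, assume $M_k^-(1)\le M_k^+(1)$.

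By Proposition \ref{diff}, a subsequence of $w^k=(v^k-u^k)/M_k^+(1)$ converges to a solution $h$ of \eqref{lin} with polynomial growth. It satisfies
\begin{equation}\label{prod}
\sup_{V_1}h=1,\qquad\sup_{V_R}h_+\cdot\sup_{V_R}h_-\le R^4\quad(R\ge1).
\end{equation}
By \eqref{gr2}, applied to $u^k-v^k$, the measure of $\{w^k<0\}\cap V_{R_0}$ is bounded away from zero. If $h\ge0$, then $h>0$ in $\cR$ by the strong maximum principle, and this measure would tend to zero. So $h$ changes sign. Since $\mu_2>2$, Lemma \ref{liou} contradicts \eqref{prod}.
\end{proof}

\begin{lemma}\label{three}
There are no three distinct elements $P_1\le P_2\le P_3$ of $\cP_c$.
\end{lemma}

\begin{proof}
Suppose there are. The functions $Q^s=(1-s)P_1+sP_3$, $0\le s\le1$, are homogeneous sub-solutions. Let $s_0\in[0,1)$ be the largest $s$ with $Q^s\le P_2$.

If $Q^{s_0}=P_2$, then $s_0>0$, and strict concavity of $\log\det$ gives $D^2P_1=D^2P_3$ almost everywhere. By homogeneity $P_1=P_3$, which is false. So $Q^{s_0}<P_2$ almost everywhere, by (F3). Then $|\{Q^s>P_2\}\cap V_{R_0}|\to0$ as $s$ decreases to $s_0$. This contradicts \eqref{gr2} with $A=R_0^2$.
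\end{proof}

\begin{lemma}\label{finite}
The set $\cP_c$ is finite. For each $u\in\cS_c$ the limit $u_\infty=\lim_{\lambda\to\infty}u_\lambda\in\cP_c$ exists. If $u_\infty=v_\infty$, then $u$ and $v$ are ordered.
\end{lemma}

\begin{proof}
If the compact set $\cP_c$ were infinite, it would contain a convergent sequence of distinct elements. By Lemma \ref{three}, any three consecutive terms contain a pair which is not ordered. These pairs satisfy \eqref{doubling} by homogeneity, contrary to Proposition \ref{nosign}.

By Theorem \ref{mono}, the limit points of $u_\lambda$ as $\lambda\to\infty$ form a nonempty connected subset of $\cP_c$. So there is exactly one.

Suppose $u_\infty=v_\infty$ and $u,v$ are not ordered. The continuous function $R^{-4}\Pi_{u,v}(R)$ is positive for large $R$ and tends to zero. Let $\lambda_k$ maximize it on $[k,\infty)$. Then $u_{\lambda_k}$ and $v_{\lambda_k}$ satisfy \eqref{doubling}, which is again impossible.
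\end{proof}

We now remove the condition on the blow-downs.

\begin{theorem}\label{line}
If $\cS_c\ne\emptyset$, then $I$ is a homeomorphism of $\cS_c$ onto an interval $(-\infty,a^+]$. Moreover, $I(u)\le I(v)$ if and only if $u\le v$.
\end{theorem}

\begin{proof}
Let $u^0,u^1\in\cS_c$ and $a\le\min(I(u^0),I(u^1))$. The function $d=\dist(\cdot,\partial V)$ is concave in $\ov V$. For $R>1$, $s\in[0,1]$ and $t\ge0$, we can therefore solve
\[
\det D^2U^{s,t}=c\ \text{ in }V_R,\qquad U^{s,t}=(1-s)u^0+su^1-td\ \text{ on }\partial V_R.
\]
By comparison, $U^{s,t}$ depends continuously on $(s,t)$ and $U^{s,0}\ge(1-s)u^0+su^1$. So $I(U^{s,0})\ge a$. By (F3), $I(U^{s,t})$ is strictly decreasing in $t$. It tends to $-\infty$ as $t\to\infty$, by convexity along rays from $0$. Hence there is a unique $t(s)\ge0$ with $I(U^{s,t(s)})=a$, and $t(s)$ is continuous.

Suppose $u^0\ne u^1$ and $I(u^0)=I(u^1)=a$. Then $t(0)=t(1)=0$, so $U^{s,t(s)}$ joins $u^0$ to $u^1$. Pick $y\in V$ with $u^0(y)\ne u^1(y)$, and any number $\theta$ between these two values. For each $R>|y|$ there is an $s$ with $U^{s,t(s)}(y)=\theta$. Letting $R\to\infty$ and using Lemma \ref{compact}, we obtain $u\in\cS_c$ with $I(u)=a$ and $u(y)=\theta$. Thus the level set $\{I=a\}$ is infinite.

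By Lemma \ref{finite}, two distinct members of this level set have the same blow-down, and so are ordered. By (F3) they have different values of $I$, a contradiction. Hence $I$ is injective.

Next take $u^0=u^1=v$ and any $a<I(v)$. The same construction gives $u\in\cS_c$ with $u\le v$ and $I(u)=a$. This proves the assertion on the order and shows that the range of $I$ is a half-line. Since the sets $\{I\ge a\}$ are compact, $I$ attains its maximum and has a continuous inverse.
\end{proof}

Assume $\cS_c\ne\emptyset$. The maps $u\mapsto u_\lambda$ are order preserving bijections of $\cS_c$. So the largest solution, which we call $P^+$, is homogeneous. By Lemma \ref{three}, $\cP_c$ has at most two elements. Let $P^-\le P^+$ be the smallest one, and put $a^-=I(P^-)$.

If $u$ is not homogeneous, then $\lambda\mapsto u_\lambda$ is injective, because $u_\lambda=u$ with $\lambda>1$ would give $u=u_\infty$. The orbit of $u$ is thus an open interval of $\cS_c$. Its end points in $\cS_c$ are fixed by all rescalings. Consequently $\{I<a^-\}$ is a single orbit $\{\un P_\lambda\}$, and if $P^-\ne P^+$, then $\{a^-<I<a^+\}$ is a single orbit $\{\ov P_\lambda\}$. Since $\un P\le P^-$, we have $\un P_\infty=P^-$. Since $I$ is unbounded below on its orbit, $\un P$ has a conical singularity.

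It remains to determine $\ov P_\infty$ and the dependence on $c$.

\begin{lemma}\label{top}
Let $Q$ be a sub-solution of \eqref{cone}. Then $\cS_c\ne\emptyset$ and $Q\le P^+$. If $Q$ is homogeneous and $Q\ne P^+$, then $P^+$ is the only solution with $u_\infty=P^+$.
\end{lemma}

\begin{proof}
The solutions in $V_R$ with boundary values $Q$ lie above $Q$. By Lemma \ref{compact} they subconverge to an element of $\cS_c$ above $Q$. This proves the first assertion.

For the second, let $u_\infty=P^+$, and put $Q^s=(1-s)Q+sP^+$ for $0<s<1$. By (F3), $Q^s<P^+$ almost everywhere. So $|\{Q^s>u_\lambda\}\cap V_{R_0}|\to0$ as $\lambda\to\infty$. Also $M(R)=\sup_{V_R}(Q^s-u)_+$ is $o(R^2)$. If $M\not\equiv0$, there are $\lambda_k\to\infty$ with $0<M(R_0\lambda_k)\le R_0^2M(\lambda_k)$, contrary to \eqref{gr2}. Hence $u\ge Q^s$. Let $s\to1$.
\end{proof}

If $P^-\ne P^+$, we may take $Q=P^-$. It follows that $\ov P_\infty=P^-$. So $I(\ov P_\lambda)$ is strictly decreasing in $\lambda$, and $\ov P_\lambda\to P^+$ as $\lambda\to0$. This makes $P^+$ stable under blow-up.

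\begin{lemma}\label{stable}
Suppose $P^-\ne P^+$ and $a^-<a<a^+$. Let $u^k\in C(\ov V_1)$ be convex and converge uniformly to $P^+$. Assume that $\det D^2u^k=c_k\to c$, and that $|u^k-q|\le\ep_k|x|^2$ on $\partial V\cap B_1$ with $\ep_k\to0$. Then for large $k$,
\[
I(u^k_r)>a\qquad\text{for all }r\in(0,1].
\]
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there is a largest $r_k\in(0,1)$ with $I(u^k_{r_k})=a$. Uniform convergence gives $r_k\to0$. By Lemma \ref{compact}, $u^k_{r_k}$ subconverges to some $v\in\cS_c$ with $I(v)=a$ and $I(v_\lambda)\ge a$ for all $\lambda\ge1$. But $v$ is a rescaling of $\ov P$, so $I(v_\lambda)<a$ for $\lambda>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
\emph{Step 1. Solutions exist for small $c$.} Let $\ep=\frac12\min_{\ov V\cap\partial B_1}\bar q$. Choose finitely many affine functions $\ell_i\le\bar q$ with $\max_i\ell_i\ge\bar q-\ep/2$ on $\ov V_1$. Solve $\det D^2u=c$ in $V_1$ with $u=\bar q$ on $\partial V_1$, and put $e(r)=\sup_{V_1}(\bar q-u_r)$ for $0<r\le1$.

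Suppose $e\le\ep$ on $(r,1]$; for $r=1$ this is no condition. Then $u_r\ge\bar q/2$ for $1<|x|\le1/r$. So the sets $\{u_r<\ell_i\}$ lie in a ball independent of $r$ and $c$, and $u_r=\ell_i$ on their boundaries. Alexandrov's estimate gives $e(r)\le\ep/2+Cc^{1/n}$, which is less than $\ep$ for small $c$. By continuity, $e<\ep$ on $(0,1]$. Letting $r\to0$ in Lemma \ref{compact}, we get an element of $\cS_c$.

\emph{Step 2. The critical constant.} Let $c^*=\sup\{c:\cS_c\ne\emptyset\}$. It is finite by Lemma \ref{bounds}. By Lemma \ref{top}, $\cS_c\ne\emptyset$ for all $c<c^*$. Lemma \ref{compact}, applied to homogeneous solutions as $c\to c^*$, shows that $\cS_{c^*}\ne\emptyset$.

\emph{Step 3. $P^-\ne P^+$ for $c<c^*$.} Apply Lemma \ref{top} with $Q\in\cP_{c^*}$. Since $\un P\ne P^+$, we get $P^-=\un P_\infty\ne P^+$.

\emph{Step 4. $P^-=P^+$ for $c=c^*$.} Suppose not. Take $c_k>c^*$ with $c_k\to c^*$, and solve $\det D^2u^k=c_k$ in $V_1$ with $u^k=P^+$ on $\partial V_1$. By comparison,
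\[
P^+-\tfrac12\big(c_k^{1/n}-(c^*)^{1/n}\big)(1-|x|^2)\le u^k\le P^+.
\]
By Lemma \ref{stable}, for a fixed large $k$, $I(u^k_r)$ is bounded below as $r\to0$. Lemma \ref{compact} then gives $\cS_{c_k}\ne\emptyset$, a contradiction.

The other assertions were proved above.
\end{proof}

The first exponent tells which of the cases a given homogeneous solution belongs to.

\begin{prop}\label{expo}
If $c<c^*$, then $\mu_1(P^-)<2<\mu_1(P^+)$. If $c=c^*$, then $\mu_1(P^+)=2$.
\end{prop}

\begin{proof}
Let $c<c^*$. Use first the notation of Section \ref{s4} for $P=P^-$, and write $P^+-P^-=\rho^2\zeta$. Then $\zeta$ is bounded, locally Lipschitz and positive almost everywhere on $\Sigma$. A point of $V\setminus\cR$ lies in a contact set $\{P^-=\ell\}$ whose extreme points are on $\partial V$, and $P^+\le\ell$ on this set by convexity. So $P^+=P^-$ on $\ov V\setminus\cR$, and $\zeta_\ep=(\zeta-\ep)_+$ has compact support in $\Sigma$.

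By (F3), $\nu=\Delta_\Sigma\zeta+2n\zeta$ is a nonnegative measure. Its absolutely continuous part is not zero, since otherwise $D^2P^+=D^2P^-$ almost everywhere. Hence
\[
\int|\nabla\zeta_\ep|^2-2n\int\zeta_\ep^2=2n\ep\int\zeta_\ep-\int\zeta_\ep\,d\nu<0
\]
for small $\ep$. Thus $\mu_1(P^-)<2$.

Now take $P=P^+$ and again write $P^+-P^-=\rho^2\zeta$. This time $\zeta>0$ on $\Sigma$, and $-\Delta_\Sigma\zeta-2n\zeta$ is a nonnegative measure whose absolutely continuous part has a density $\gamma\not\equiv0$. Testing with $\phi^2/\zeta$ gives
\[
\int|\nabla\phi|^2\ge\int(2n+\gamma/\zeta)\phi^2
\]
for $\phi\in C_c^\infty(\Sigma)$. By Fatou's lemma this holds for $\phi_1$. Thus $\mu_1(P^+)>2$.

Let $c=c^*$ and $P=P^+$. Let $\lambda_k$ maximize $R^{-2}\sup_{V_R}(P-\un P)$ on $[k,\infty)$, and normalize $P-\un P_{\lambda_k}$ to have supremum $1$ on $V_1$. By Proposition \ref{diff}, these functions subconverge to a nonzero solution $h\ge0$ of \eqref{lin} with at most quadratic growth. Its coefficient $a_1$ in Lemma \ref{liou} is positive, so $\mu_1\le2$.

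If $\mu_1<2$, take $b$ from Lemma \ref{sub} with $\mu=2$ and extend it by zero. For small $t>0$, $P+tb$ has positive definite Hessian with determinant greater than $c$ in $C_E$. Near each point of $V\cap\partial C_E$ it is the maximum of two smooth convex functions. So it is a sub-solution of \eqref{cone} which is not below $P^+$. This contradicts Lemma \ref{top}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{explicit}]
(a) For $y\in\R^k$, the map $u\mapsto u(x',x''+y)-y\cdot x''-|y|^2/2$ is an order preserving bijection of $\cS_c$, so it fixes $P^+$. Hence $P^+-|x''|^2/2$ depends only on $x'$ and solves the problem in $V'$. By Theorem \ref{line} in $V'$, the solutions $u'(x')+|x''|^2/2$ form a connected subset of $\cS_c$. This subset contains $P^+$ and all rescalings of a solution with a conical singularity. So it is all of $\cS_c$.

(b) For $P=q$ we have $\Sigma=V\cap\mathbb S^{n-1}$ with its round metric. By Proposition \ref{expo}, $q=P^+$ if and only if $\lambda_1\ge2n$, and $P^-=P^+$ if and only if $\lambda_1=2n$.

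(c) Let $h=x_n^2-|x'|^2$. The form $q+th$ is positive definite for $t$ in a bounded open interval, and $\det D^2(q+th)$ vanishes at its ends. Let $\bar c$ be the maximum of this determinant, attained by $P=q+\bar th$. Then $P^{ij}h_{ij}=0$. So $h$ is a positive solution of \eqref{lin} of degree two, and $\mu_1(P)=2$. By Proposition \ref{expo}, $\bar c=c^*$. Each $c<\bar c$ is attained by two forms $q+th$, which must be $P^\pm$. For $q=|x|^2/2$, maximize $(1+2t)(1-2t)^{n-1}$.
\end{proof}

\section{Asymptotics at the corners}\label{s6}

Let $0$ be a corner of $\Omega$, and let $v\in C(\ov\Omega)$ be convex with $v=O(|x|^2)$ on $\partial\Omega$. By \eqref{chord}, $v\le C|x|^2$. So $v$ is differentiable at $0$ if $v\ge0$. Conversely, suppose $v=p\cdot x+o(|x|)$. Then $p\cdot x=0$ on $\partial V$, which spans $\R^n$. Hence $p=0$, and $v\ge0$ by convexity. Thus $v$ has a conical singularity exactly when it is not differentiable at $0$.

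\begin{proof}[Proof of Theorem \ref{main2}]
Suppose $u\ge0$, and let $c=f(0)$. By Lemma \ref{compact}, every sequence $u_{r_k}$ with $r_k\to0$ has a subsequence converging to a nonnegative element of $\cS_c$. So $c\le c^*$, and the limit points of the continuous function $J(r)=I(u_r)$ as $r\to0$ lie in $[a^-,a^+]$.

Suppose $J$ has no limit, and choose $a,a'$ with $\liminf J<a<a'<\limsup J$. There are $r_k<r_k'\to0$ such that
\[
J(r_k)=a,\qquad J(r_k')=a',\qquad J\ge a\ \text{ on }[r_k,r_k'].
\]
By Theorem \ref{line}, $u_{r_k}$ converges to the unique $v\in\cS_c$ with $I(v)=a$, which is a rescaling of $\ov P$. Since $a'\ne a$, we have $\liminf r_k'/r_k>1$. Hence $I(v_\lambda)\ge a$ for $\lambda>1$ close to $1$. This is impossible, as $I(v_\lambda)$ is strictly decreasing.

So $J$ has a limit. Since $I$ is injective on $\cS_c$, $u_r$ has a single limit $P$ as $r\to0$. Such a limit is homogeneous, and therefore equals $P^+$ or $P^-$.
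\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(i) We have $0\le\un u\le u\le C|x|^2$. By Theorem \ref{main2}, $u=P+o(|x|^2)$ with $P\in\cP_c$. Suppose $P=P^-\ne P^+$. By Proposition \ref{expo} we can choose $\mu\in(\mu_1(P),2)$. Let $E$ and $b$ be given by Lemma \ref{sub}.

By (F2), $D^2u_r\to D^2P$ on compact subsets of $\cR(P)$. So for small $r_0$, the set $(\ov{C_E}\cap\ov B_{r_0})\setminus\{0\}$ lies in $\cR(u)$, and $u^{ij}b_{ij}>0$ there. By (F3), $w=u-\un u$ is a positive viscosity supersolution of $u^{ij}w_{ij}=0$ in $\cR(u)$. For small $\ep>0$ we have $w\ge\ep b$ on $\partial(C_E\cap B_{r_0})$, and hence in $C_E\cap B_{r_0}$. Since $\mu<2$, this contradicts $w\le C|x|^2$.

(ii) \emph{Step 1. A comparison function.} The function $\rho=\sqrt{2P^+}$ is convex, being a Minkowski functional. So $P^+-\ep\rho^3$ is convex on $\ov V_1$ for small $\ep>0$. Solve
\[
\det D^2v=c\ \text{ in }V_1,\qquad v=P^+-\ep\rho^3\ \text{ on }\partial V_1.
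\]
Then $P^+-C\ep\le v\le P^+$. By Lemma \ref{stable} we can fix $\ep$ such that $\inf_{r\le1}I(v_r)>a^-$. The rescalings $v_r$ are then locally bounded, so $v$ has no conical singularity, and Theorem \ref{main2} gives $v=P^++o(|x|^2)$. Put $H=P^+-v\ge0$. There are $\delta>0$ and $\theta\in(0,1)$, depending only on $V,q,c$, such that
\[
H\ge\delta\ \text{ on }\ov V\cap\partial B_1,\qquad H\le\tfrac12\delta\theta^2\ \text{ in }V_\theta.
\]

\emph{Step 2. Iteration.} Let $e(r)=\sup_{V_1}|u_r-P^+|$, and take $r$ so small that $\Omega\cap B_{2r}=V_{2r}$ and $t=e(r)/\delta\le1$. For $\eta=Cr^\beta$ we have
\[
|f(rx)^{1/n}-c^{1/n}|\le\eta\ \text{ in }V_1,\qquad|u_r-q|\le\eta\ \text{ on }\partial V\cap B_1.
\]
Let $\psi=\eta(|x|^2/2-2)$, so that $-2\eta\le\psi\le-\eta$ in $V_1$. On $\partial V_1$,
\[
(1-t)P^++tv+\psi\le u_r,\qquad u_r+tv+\psi\le(1+t)P^+.
\]
In each inequality the left side has at least the Monge-Amp\`ere measure of the right side, by (F1). So both hold in $V_1$, and $|u_r-P^+|\le tH+2\eta$ there. Restricting to $V_\theta$, we obtain
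\[
e(\theta r)\le\tfrac12e(r)+C\theta^{-2}r^\beta
\]
for all small $r$. Iteration gives $e(r)\le Cr^\alpha$ for any $\alpha\in(0,\beta)$ with $\theta^\alpha>1/2$.
\end{proof}

\end{document}
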